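\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.5cm]{geometry}

\newtheorem{defn}{Definition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{pro}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\theoremstyle{remark}
\newtheorem{exa}[defn]{Example}
\newtheorem{rem}[defn]{Remark}

\newcommand{\Aff}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Inj}{\operatorname{Inj}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\SL}{\operatorname{SL}}

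\title{Twisted flag varieties and the Grothendieck ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider two central simple algebras of the same degree which generate the same subgroup of the Brauer group. We prove that their flag varieties have the same class in the Grothendieck ring of varieties. Nothing is inverted, and the ground field is any field whose characteristic is zero or exceeds an explicit bound. For Severi--Brauer varieties the bound is vacuous, which gives the motivic Amitsur conjecture of Lin, Sechin and Shinder. We also expand the class of any twisted flag variety in terms of generalised Severi--Brauer varieties. In characteristic zero, we determine the subring generated by the affine line and the Severi--Brauer varieties of $p$-primary algebras.
\end{abstract}

\section{Introduction}
In 1955 Amitsur \cite{Am} showed that the function field of the Severi--Brauer variety of a central simple $k$-algebra $A$ splits exactly the multiples of $[A]\in\Br(k)$. Let us call two algebras $A$ and $A'$ \emph{Amitsur equivalent} if they have the same degree $n$ and
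\[\ZZ[A]=\ZZ[A']\subseteq \Br(k).\]
Amitsur conjectured that their Severi--Brauer varieties are then birational. Krashen \cite{Kr} studied the same question for twisted Grassmannians. It makes sense for every flag variety $\Fl_{\mathbf d}(A)$, which parametrises chains of right ideals of reduced dimensions $\mathbf d=(d_1<\dots<d_s)$.

There is a parallel question in the Grothendieck ring of varieties $K_0(k)$. Lin, Sechin and Shinder \cite[Conj.~1.1]{LSS} conjecture that Amitsur equivalent algebras have Severi--Brauer varieties $X,X'$ with $[X]=[X']$. The two projections of $X\times X'$ show that $[X]-[X']$ is killed by $[\PP^{n-1}]$, and the difficulty is to remove this factor. We treat all flag varieties. The \emph{level} of $\Fl_{\mathbf d}(A)$ is the integer $\gcd(\ind A,d_1,\dots,d_s)$.

\medskip
\noindent\textbf{Theorem A} (see Thm.~\ref{thm:flags}).
\textit{Let $A$ and $A'$ be Amitsur equivalent, and let $g$ be the level of $\Fl_{\mathbf d}(A)$. If the characteristic of $k$ is zero or greater than $g$, then}
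\[[\Fl_{\mathbf d}(A)]=[\Fl_{\mathbf d}(A')]\quad\text{in }K_0(k).\]
\textit{If $\ind A$ is squarefree, this holds in every characteristic.}
\medskip

Severi--Brauer varieties have level $1$, so the conjecture of \cite{LSS} holds over every field. We do not prove that the varieties are birational, and we leave open the case of characteristic at most $g$ when the index is not squarefree.

The proof finds enough annihilators of the difference of the two classes to generate the unit ideal. In level $1$ they come from Weil restrictions and from isogenies of tori. In higher level they come from a Quot scheme, whose $\GG_m$-orbits we count in two ways. The passage from Grassmannians to flags rests on the following statement, where $\LL=[\Aff^1]$.

\medskip
\noindent\textbf{Theorem B} (see Thm.~\ref{thm:words}).
\textit{Let $D$ be the division algebra of $A$, over any field. There are polynomials $c_e\in\ZZ[q]$, depending only on $n$, $\mathbf d$ and $\deg D$, such that}
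\[[\Fl_{\mathbf d}(A)]=\sum_{e\mid g}c_e(\LL)\,[\Fl_e(D)].\]

Together these results give all relations in two natural subrings of $K_0(k)$.

\medskip
\noindent\textbf{Theorem C} (see Thm.~\ref{thm:rings}).
\textit{Let $k$ have characteristic zero and let $p$ be a prime. The $\ZZ[\LL]$-algebra generated by the Severi--Brauer varieties of $p$-primary classes is a free module, with a basis indexed by the finite $p$-subgroups of $\Br(k)$. If $\al$ has index $p^a$, the $\ZZ[\LL]$-algebra generated by the flag varieties of all generators of $\ZZ\al$ is free of rank $a+1$. Both algebras embed in the Grothendieck ring of integral Chow motives.}

\subsection{Relation to previous work}
Amitsur's conjecture is known for cyclic algebras \cite{Am}, for solvable crossed products \cite{Ro}, in the cases treated by Tregub \cite{Tr}, and when the index is not a prime power \cite{Ko25}. Birationality does not by itself give equality in $K_0(k)$. Proposition~\ref{pro:tower} is a piecewise form of the argument of Amitsur and Roquette.

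The closest work is \cite{LSS}. It proves that the integral Chow motives of $X$ and $X'$ become isomorphic after adding Tate motives, and it obtains similar statements for other homogeneous varieties. The motives themselves are isomorphic only if $[A']=\pm[A]$, by Karpenko \cite{Ka}. Decompositions of motives of twisted flag varieties, analogous to Theorem~B, appear in \cite{Ka,CPSZ}. Koll\'ar \cite{Ko05} described the subring of $K_0(k)$ generated by conics, and Hogadi \cite{Ho} treated Severi--Brauer surfaces. Theorem~C covers all $p$-primary classes.

Several of our tools are familiar. Classes of quasi-split tori were computed by R\"okaeus \cite{Rk}, and isomorphisms between such tori are used in \cite{Tor}, following Ganz, to produce relations in $K_0(k)$. Lemma~\ref{lem:isogeny} is a variant of the Whitehead lemma, of the kind used in the theory of genera of lattices. Torus actions on Quot schemes of curves were studied by Bifet \cite{Bif}.

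\subsection{Structure of the paper}
Section~\ref{sec:term} fixes conventions. Section~\ref{sec:setup} collects facts on Weil restrictions and Grassmannians. Section~\ref{sec:tori} constructs isomorphisms between torsors under tori. Section~\ref{sec:SB} treats level $1$. Section~\ref{sec:words} proves Theorem~B, and Section~\ref{sec:flags} proves Theorems~A and~C.

\section{Terminology}\label{sec:term}
\subsection{Conventions}
A variety is a separated scheme of finite type over a field. Points are scheme-theoretic, and a property holds \emph{at} a point if it holds over the residue field. Two varieties are \emph{piecewise isomorphic} if they have finite stratifications with isomorphic reduced strata. We have $[Y]=[Y']$ if and only if $Y\sqcup Z$ and $Y'\sqcup Z$ are piecewise isomorphic for some $Z$.

We use freely the following consequences of spreading out and Noetherian induction; see \cite{NS}.
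\begin{enumerate}
\item Let $Y,Y'$ be varieties over a variety $S$. If their fibres at every point are isomorphic, then $Y$ and $Y'$ are piecewise isomorphic. If their fibres at every point have the same class, then $[Y]=[Y']$. In particular, if $z\in K_0(k)$ vanishes at every point of $S$, then $[S]z=0$.
\item A morphism which is bijective on $K$-points for all fields $K$ is a piecewise isomorphism. If it is $\GG_m$-equivariant, the strata can be taken invariant.
\item The functor $K_0$ commutes with increasing unions of fields.
\end{enumerate}

\subsection{Notation}
Let $\al\in\Br(k)$, and let $n$ be a multiple of $\ind\al$.

\medskip
\noindent\begin{tabular}{ll}
$A_n(\al)$ & is the central simple algebra of degree $n$ and class $\al$.\\
$G_{d,n}(\al)$ & is $\Fl_d(A_n(\al))$, and $X_n(\al)=G_{1,n}(\al)$.\\
$R_{F/k}$ & is Weil restriction along an \'etale algebra $F$.\\
$T_{E/F}$ & is the $k$-torus $R_{E/k}\GG_m/R_{F/k}\GG_m$, for \'etale $k$-algebras $F\subseteq E$.\\
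$(m)_q$ & is the polynomial $1+q+\dots+q^{m-1}$.
\end{tabular}

\begin{rem}[coprime integers]
By Euclid's algorithm, $(a)_q$ and $(b)_q$ generate the unit ideal of $\ZZ[q]$ when $\gcd(a,b)=1$.
\end{rem}

\begin{rem}[twisting]
Over a separable closure $k_s$ we write $A_n(\al)=\End V$ and describe varieties in terms of $V$. All such constructions are $\PGL(V)$-equivariant, so they descend to $k$. Throughout, $\al'=r\al$, with $r>0$ prime to the order of $\al$. The classes $\al$ and $\al'$ have the same index over every extension of $k$.
\end{rem}

\section{Setup}\label{sec:setup}
\subsection{Weil restrictions}
If $\GG_m$ acts on $S$, let $K_0^{\GG_m}(S)$ be the ring generated by the $\GG_m$-varieties over $S$, subject only to the scissor relations for invariant subvarieties.

\begin{lem}\label{lem:weil}
Let $F/k$ be a finite separable extension, and let $Y,Y'$ be quasi-projective $F$-varieties with $[Y]=[Y']$ in $K_0(F)$. Let $S'$ be an $F$-variety with a $\GG_m$-action, possibly trivial, and let $S'\to S$ be an equivariant finite \'etale morphism of $k$-varieties. Then $R_{S'/S}(Y_{S'})$ and $R_{S'/S}(Y'_{S'})$ have the same class in $K_0^{\GG_m}(S)$.
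\end{lem}
\begin{proof}
We argue by induction on the degree $m$ of $S'\to S$, and write $R$ for the Weil restriction. Choose an affine $Z$ such that $Y\sqcup Z$ and $Y'\sqcup Z$ are piecewise isomorphic. An \'etale algebra over a field is a product of fields. So replacing a variety by the disjoint union of its strata does not change the field-valued points of its Weil restriction. Hence $[R(Y\sqcup Z)]=[R(Y'\sqcup Z)]$.

Let $S_j\to S$ parametrise the $j$-element subsets of the fibres of $S'$, with universal subset $J$ and complement $J^c$. Then
\[R(Y\sqcup Z)=\bigsqcup_{j=0}^m R_{J/S_j}(Y_J)\times_{S_j}R_{J^c/S_j}(Z_{J^c}).\]
By induction, the terms with $j<m$ have the same class for $Y$ and $Y'$. Therefore so does the term with $j=m$.
\end{proof}

\subsection{Grassmannians}
The variety $G_{d,n}(\al)$ has a $K$-point if and only if $\ind\al_K$ divides $d$. At such a point, the endomorphism algebras of the tautological subspace and quotient have class $\al_K$. A subspace of $V_1\oplus V_2$ determines its intersection with $V_1$ and its image in $V_2$, and the fibres of this map are affine spaces. Iterating, for $\ind\al\mid l$ we obtain
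\begin{equation}\label{eq:cells}
[G_{d,sl}(\al)]=\sum_{a_1+\dots+a_s=d}\LL^{\sum_{j<j'}(l-a_j)a_{j'}}\prod_{j=1}^s[G_{a_j,l}(\al)].
\end{equation}
Set $x_n=[X_n(\al)]-[X_n(\al')]$. Taking $d=1$ gives
\begin{equation}\label{eq:mult}
x_{sl}=(s)_{\LL^l}\,x_l.
\end{equation}

\subsection{Subfields}
For an \'etale $k$-algebra $F$ and a field $K\supseteq k$, Hilbert's Theorem 90 gives
\[H^1(K,T_{F/k})=\ker\big(\Br(K)\to\Br(F\otimes K)\big).\]
If $F$ splits $\al$, let $U_F(\al)$ be the corresponding torsor. We fix the sign so that it is the open $T_{F/k}$-orbit in $X_{\dim F}(\al)$.

Let $F$ now be a field of degree $m$, and let $e$ be a multiple of $\ind\al_F$. Then $F$ embeds in $A_{me}(\al)$. This gives a decomposition $V=\bigoplus_\sigma V_\sigma$, indexed by $\Hom(F,k_s)$, with $\dim V_\sigma=e$. Let $X^\circ_{F,e}(\al)\subseteq X_{me}(\al)$ be the open set where all components are nonzero. There is a projection
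\begin{equation}\label{eq:proj}
X^\circ_{F,e}(\al)\longrightarrow R_{F/k}X_e(\al_F).
\end{equation}
Its fibre over a $K$-point $(\ell_\sigma)$ is the open orbit in the twisted linear subspace $\PP(\bigoplus\ell_\sigma)$. So this fibre is $U_{F\otimes K}(\al_K)$.

\begin{lem}\label{lem:boundary}
Suppose that over every finite separable extension $K\neq k$ we have $x_l=0$ for all multiples $l$ of $\ind\al_K$. Then
$x_{me}=[X^\circ_{F,e}(\al)]-[X^\circ_{F,e}(\al')]$.
\end{lem}
\begin{proof}
Stratify the complement of $X^\circ_{F,e}(\al)$ by the set $J$ of nonzero components. The stratum of $J$ is defined over the fixed field $k_J$ of the stabiliser of $J$. We have $k_J\ne k$, because the Galois action on $\Hom(F,k_s)$ is transitive. The closure of the stratum is $X_{|J|e}(\al_{k_J})$, and its boundary consists of strata of smaller sets, taken over extensions of $k_J$. By induction on $|J|$, the stratum has the same class for $\al$ and $\al'$ over every finite separable extension of $k_J$.
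\end{proof}

\section{Torsors under tori}\label{sec:tori}
\subsection{Cyclic towers}
A \emph{$p$-tower} is an extension obtained by successive cyclic extensions of degree $p$.

\begin{pro}\label{pro:tower}
If $\al$ is split by a $p$-tower of degree $N$, then $X_N(\al)$ and $X_N(\al')$ are piecewise isomorphic.
\end{pro}
\begin{proof}
We may assume $p\nmid r$, and we use induction on $N$. Let $F/k$ be the first step of the tower, let $\sigma$ generate its Galois group, and put $e=N/p$. By induction $X_e(\al_F)$ and $X_e(\al'_F)$ are piecewise isomorphic. Hence so are their Weil restrictions.

The ring $\ZZ[\sigma]/(1+\sigma+\dots+\sigma^{p-1})$ acts on $T_{F/k}$. The element $\sigma$ acts trivially on $H^1(K,T_{F/k})\subseteq\Br(K)$, so the cyclotomic unit $1+\sigma+\dots+\sigma^{r-1}$ acts as multiplication by $r$. Thus the fibres of \eqref{eq:proj} for $\al$ and $\al'$, at corresponding points, are isomorphic varieties. This settles the open strata.

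The Galois group acts freely on the nonempty proper subsets $J$. So each remaining stratum is an $F$-variety. It projects to $X_e(\al_F)$ with fibres $(\Aff^e\setminus 0)^{|J|-1}$, and the induction hypothesis applies again.
\end{proof}

We use two theorems on Brauer groups; see \cite[Chapters 8 and 9]{GS}. If $K$ contains a primitive $p$th root of unity, then $\Br(K)[p]$ is generated by symbols $(a,b)$ (Merkurjev--Suslin). If $K$ has characteristic $p$, then $\Br(K)[p]$ is generated by cyclic algebras of degree $p$ (Teichm\"uller). In both cases, induction on the order shows that every $p$-primary class is split by a $p$-tower.

\subsection{Isogenies}
\begin{lem}\label{lem:isogeny}
Let $T,S',S$ be tori such that $T^s\times S'$ is isogenous to $S$. Let $\xi\in H^1(k,T)$ have order $b$ prime to $r$. Then the torsors $U_\xi$ and $U_{r^s\xi}$ satisfy
\[U_\xi\times S'\times S\cong U_{r^s\xi}\times S'\times S.\]
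\end{lem}
\begin{proof}
Write $N_T,N_{S'},N_S$ for the cocharacter lattices. The isogeny makes the Galois lattices
\[N=N_T\oplus N_{S'}\oplus N_S,\qquad N_0=N_T\oplus N_{S'}\oplus(N_T^s\oplus N_{S'})\]
commensurable. Choose $c>0$ with $cN\subseteq N_0$ and $cN_0\subseteq N$, and put $m=bc^2$. Changing $r$ modulo $b$, we may assume that it has an inverse $r^*$ modulo $m$.

Lift the matrices
\[\operatorname{diag}(r^s,r^*,\dots,r^*)\in\SL_{s+1}(\ZZ/m),\qquad \operatorname{diag}(r,r^*)\in\SL_2(\ZZ/m)\]
to integer matrices of determinant $1$. Acting on the copies of $N_T$ and of $N_{S'}$ respectively, they define an equivariant automorphism $\gamma$ of $N_0$. Let $\delta$ act on the three summands of $N$ by $r^s$, $r$ and $r^*$. Then
\[\gamma-\delta\in m\End N_0\subseteq b\End N.\]
So $\gamma$ preserves $N$. Having determinant $1$, it is an automorphism of $T\times S'\times S$. It acts on $(\xi,0,0)$ as $\delta$ does, and sends it to $(r^s\xi,0,0)$.
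\end{proof}

\subsection{Affine planes}
The isogenies we need come from torsors under forms of $(\ZZ/p)^2$. Write $\pi_E$ for the permutation character of an \'etale algebra $E$.

\begin{lem}\label{lem:plane}
Let $p$ be an odd prime, invertible in $K$, with $\Br(K)[p]\neq0$. Put $K'=K(\mu_p)$. There are \'etale $K$-algebras $E$ and $\Lambda\subset C\subset E\otimes\Lambda$ with the following properties.
\begin{enumerate}
\item The algebra $E$ has degree $p^2$, and $E\otimes K'$ is a field. Both inclusions have degree $p$.
\item The algebra $\Lambda$ is split by $K'$ and has $K$ as a factor. The character $\pi_\Lambda$ takes only the values $2$ and $p+1$.
\item We have $\pi_E-1=\pi_C-\pi_\Lambda$.
\end{enumerate}
In particular, $K$ has a separable extension of degree $p$.
\end{lem}
\begin{proof}
The order of $\Delta=\Gal(K'/K)$ divides $p-1$, so $\Br(K')[p]\ne0$. Hence some symbol over $K'$ is nonzero. Since $p$ is odd, $(a,a)=(a,-1)=0$. So $H^1(K',\ZZ/p)$ has dimension at least $2$.

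The action of $\Delta$ on this space is diagonalisable. Choose a stable plane, and let $M$ be its dual. The tautological class in $H^1(K',M)^\Delta=H^1(K,M)$ defines an $M$-torsor $\operatorname{Spec}E$, which is connected over $K'$. Let $\operatorname{Spec}\Lambda$ be the set of lines $\lambda\subset M$. Let $\operatorname{Spec}C$ be the disjoint union of the quotients $(\operatorname{Spec}E)/\lambda$. This gives (1).

An element of $\Delta$ fixes either two lines or all of them, and some line is fixed by all of $\Delta$. This gives (2). For (3), Fourier analysis decomposes the functions of sum zero on an affine plane over $\FF_p$ as the direct sum, over all $\lambda$, of the functions of sum zero on its quotient by $\lambda$. Finally, the quotient by a $\Delta$-stable line is a field of degree $p$.
\end{proof}

\section{Severi--Brauer varieties}\label{sec:SB}
\begin{thm}\label{thm:SB}
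Over every field, $[X_n(\al)]=[X_n(\al')]$.
\end{thm}

The proof occupies this section. By \eqref{eq:mult} it suffices to take $n=\ind\al$. Suppose that the theorem fails, and choose a counterexample whose index $n$ is minimal among all fields. Write $X$, $X'$ and $x=[X]-[X']\ne0$. By minimality, $[Z]x=0$ whenever the index of $\al$ is less than $n$ at every point of $Z$.

\subsection{Reductions}
Suppose $n=n_1n_2$ with coprime $n_j>1$, and write $\al=\al_1+\al_2$ with $\ind\al_j=n_j$. Then $[X_{n_j}(\al_j)]$ kills $x$. As $\al_j$ splits at every point of $X$ and of $X'$, this says that $(n_j)_\LL\,x=0$ for $j=1,2$. Hence $x=0$, a contradiction. So $n$ is a power of a prime $p$. The same argument with $Z=X$ gives $(n)_\LL\,x=0$.

By Zorn's lemma, we may replace $k$ by a maximal subfield of $k_s$ over which $x\neq0$. The index is still $n$, by minimality. Over a proper finite separable extension, either the index drops, or it equals $n$ and $x$ vanishes. So Lemma~\ref{lem:boundary} applies. Moreover, any variety defined over such an extension kills $x$.

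Choose a maximal ideal containing the annihilator of $x$. Let $\varphi\colon K_0(k)\to\Omega$ be the quotient map, and put $q=\varphi(\LL)$. Then $(n)_q=0$, so $q^n=1$. By \eqref{eq:mult}, we reach a contradiction as soon as
\begin{equation}\label{eq:goal}
[Z]\,x_N=0\quad\text{for some $Z$ and $N$ with}\quad (N/n)\,\varphi[Z]\neq0.
\end{equation}

\begin{lem}\label{lem:values}
Let $k\subseteq F\subseteq E$ be finite separable extensions, and put $m=[F:k]$. Then
\[\varphi[R_{F/k}\PP^{e-1}]=(e)_{q^m}\quad(e\geq 1),\qquad \varphi[T_{E/F}]=([E:F])_{q^m}.\]
\end{lem}
\begin{proof}
Decompose $\PP^{e-1}$ into its cells. The strata of $R_{F/k}\PP^{e-1}$ are indexed by the functions from $\Hom(F,k_s)$ to the set of cells. The constant functions contribute $(e)_{\LL^m}$. The other strata are defined over proper extensions of $k$, so $\varphi$ kills them.

The torus $T_{E/F}$ is open in $R_{F/k}\PP(E)$. Its complement is stratified by nonempty proper subsets of $\Hom(E,k_s)$, and $\varphi$ kills these strata for the same reason.
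\end{proof}

\begin{lem}\label{lem:char}
The prime $p$ is odd, and it is invertible in $\Omega$ and in $k$.
\end{lem}
\begin{proof}
Suppose that $\Gal(k_s/k)$ is a pro-$p$ group. Then a maximal separable subfield of $A_n(\al)$ is a $p$-tower, and Proposition~\ref{pro:tower} gives $x=0$. So this is not the case, and Sylow's theorem gives a separable extension $F$ of degree $m>1$ prime to $p$.

At a point of $R_{F/k}X_F$, the class $\al$ is split by an \'etale algebra of degree $m$, so it is zero. By \eqref{eq:proj},
\[[X^\circ_{F,n}(\al)]=[T_{F/k}]\,[R_{F/k}X_F],\]
and likewise for $\al'$. Since $[X_F]=[X'_F]$, Lemmas~\ref{lem:weil} and~\ref{lem:boundary} give $x_{mn}=0$. By \eqref{eq:goal} we must have $m=0$ in $\Omega$. Hence $p\ne0$ in $\Omega$.

Now Proposition~\ref{pro:tower} and \eqref{eq:goal} show that no $p$-tower splits $\al$. So $k$ does not have characteristic $p$ and does not contain a primitive $p$th root of unity. In particular $p\neq2$.
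\end{proof}

Lemma~\ref{lem:plane} therefore applies to every separable extension $K$ of degree less than $n$. It follows that $k$ has separable extensions of every degree dividing $n$.

\subsection{The case $n\geq p^2$}
Let $F$ have degree $n/p$. The index of $\al$ is less than $n$ at every point of $R_{F/k}X_F$, so this variety kills $x$. At the points of $X$ and $X'$ it becomes $R_{F/k}\PP^{n-1}$, which therefore also kills $x$. Thus
\[0=(n)_{q^{n/p}}=(n/p)\cdot(p)_{q^{n/p}}.\]
As $p\neq0$ in $\Omega$, the element $q$ has order exactly $n$.

Let $K$ have degree $n/p^2$, and let $E,C,\Lambda$ be given by Lemma~\ref{lem:plane}. Choose a separable splitting field $\widetilde E$ of $\al_E$ of $p$-power degree over $E$. Put $N=[\widetilde E:k]$ and $T=T_{\widetilde E/k}$. By Lemma~\ref{lem:boundary},
\begin{equation}\label{eq:xN}
x_N=[U_{\widetilde E}(\al)]-[U_{\widetilde E}(r\al)].
\end{equation}
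By Lemma~\ref{lem:plane}(3), the torus $T$ is isogenous to
\[S=T_{\widetilde E/E}\times T_{C/\Lambda}\times T_{K/k}.\]
So $[S]x_N=0$, by Lemma~\ref{lem:isogeny} with $s=1$.

We evaluate $\varphi[S]$ by Lemma~\ref{lem:values}. The first factor gives $N/n$, and the last gives $(n/p^2)_q$. A field factor of $\Lambda$ has degree $c$ prime to $p$ over $K$, and the factor of $C$ above it is a field. It contributes $(p)_\zeta$, where $\zeta=q^{cn/p^2}$ has order $p^2$. All these values are nonzero, so \eqref{eq:goal} holds.

\subsection{The case $n=p$}
Apply Lemma~\ref{lem:plane} to $K=k$. Choose $\widetilde E$, $N$ and $T$ as before, so that \eqref{eq:xN} holds. Put $\tau=\pi_E-1$ and $\theta=\pi_\Lambda-1$, and set
\[S_0=T_{\widetilde E/E},\qquad S_1=T_{E\otimes\Lambda/C},\qquad S_2=T_{E\otimes\Lambda\otimes\Lambda/C\otimes\Lambda}.\]
The character of $S_1$ is $\pi_E\pi_\Lambda-\pi_C=\theta\tau$, and that of $S_2$ is $(\theta+1)\theta\tau$. Since $(\theta-1)(\theta-p)=0$, we have
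\[p\tau+(\theta+1)\theta\tau=(p+2)\theta\tau.\]
Hence $T^p\times S_2$ is isogenous to $S=S_0^p\times S_1^{p+2}$. As $r^p\al=r\al$, Lemma~\ref{lem:isogeny} gives $[S_2\times S]\,x_N=0$.

By Lemma~\ref{lem:plane}(1) and (2), each $S_j$ is a product of tori $T_{F'/F}$, where $F\subseteq F'$ are fields, $p$ divides $[F:k]$, and $[F':F]$ is a power of $p$. Since $q^p=1$, such a torus has $\varphi[T_{F'/F}]=[F':F]\neq0$. So \eqref{eq:goal} holds again. This proves Theorem~\ref{thm:SB}. \qed

\section{Towers of Grassmannians}\label{sec:words}
Fix a positive multiple $h$ of $\ind\al$. The index drops at the points of a Grassmannian, so algebras of smaller degree become available there. The following definition keeps track of this.

\begin{defn}
A \emph{word} is a sequence $w=(d_1,n_1)\cdots(d_s,n_s)$ with $0\le d_j\le n_j$, such that $\gcd(h,d_1,\dots,d_{j-1})$ divides $n_j$ for every $j$. Its \emph{level} is $\gcd(h,d_1,\dots,d_s)$.
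\end{defn}

By spreading out, there is a tower of varieties $Y_s\to\dots\to Y_0=\operatorname{Spec}k$ in which the fibre of $Y_j$ at $y\in Y_{j-1}$ is $G_{d_j,n_j}(\al_{k(y)})$. It is unique up to piecewise isomorphism. We call $[Y_s]$ the \emph{value} of $w$ at $\al$. For example, if $h\mid n$, then $[\Fl_{\mathbf d}(A_n(\al))]$ is the value of $(d_s,n)(d_{s-1},d_s)\cdots(d_1,d_2)$. Products of flag varieties correspond to concatenations.

\begin{thm}\label{thm:words}
Let $w$ be a word of level $g$. There are polynomials $c_e\in\ZZ[q]$, depending only on $w$ and $h$, such that the value of $w$ at $\al$ is $\sum_{e\mid g}c_e(\LL)[G_{e,h}(\al)]$.
\end{thm}
\begin{proof}
We only use identities which hold for all $k$ and $\al$. Let $u$ be a word of level $l$. The letters $(0,n)$ and $(n,n)$ may be deleted, and the last letter of $u(d,sl)$ may be expanded by \eqref{eq:cells}. We also have
\begin{align}
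u(d,n)(d',n')&=u(d',n')(d,n)&&\text{if $l\mid n$ and $l\mid n'$},\label{eq:swap}\\
u(d,n)(e,d)&=u(e,n)(d-e,n-e).\label{eq:twostep}
\end{align}
The two sides of \eqref{eq:twostep} parametrise the same two-step flags.

We argue by induction on $g$, and write $\equiv$ for equality modulo $\ZZ[\LL]$-combinations of words whose level properly divides $g$. Formula \eqref{eq:cells} gives
\begin{align}
u(g,sl)&\equiv(s)_{\LL^{gl}}\cdot u(g,l)&&\text{if }g\mid l,\label{eq:c1}\\
u(d,sg)&\equiv\binom{s}{d/g}_{\LL^{g^2}}\cdot u&&\text{if $l=g$ and $g\mid d$},\label{eq:c2}
\end{align}
with a Gaussian binomial coefficient in the second line. If $g\mid l$, set $\bar u=u(g,l)$. We claim that $\bar u$ is congruent to a multiple of the one-letter word $(g,h)$. As $\bar w=w$, this proves the theorem.

The claim holds for the empty word. Assume it for $u$, and let $v=u(d,n)$ have level $l'=\gcd(l,d)$ divisible by $g$. We may take $d>0$. By \eqref{eq:c1}, \eqref{eq:swap} and \eqref{eq:twostep},
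\begin{align*}
(l/l')_{\LL^{gl'}}\cdot\bar v&\equiv v(g,l)=\bar u(d,n),\\
(d/l')_{\LL^{gl'}}\cdot\bar v&\equiv v(g,d)=u(g,n)(d-g,n-g).
\end{align*}
By \eqref{eq:c2} and \eqref{eq:c1}, both right-hand sides are congruent to multiples of $\bar u$. The integers $l/l'$ and $d/l'$ are coprime, so $\bar v$ is congruent to a multiple of $\bar u$ as well.
\end{proof}

\begin{exa}
In level $1$ there is a single coefficient, which can be read off from the split case. Thus $[G_{2,5}(\al)]=(1+\LL^2)[X_5(\al)]$.
\end{exa}

\section{Flag varieties}\label{sec:flags}
\subsection{Counting orbits}
By generic existence of quotients and Hilbert's Theorem 90, every $\GG_m$-variety $Z$ has an invariant stratification whose strata are either pointwise fixed or of the form $B\times(\GG_m/\mu_e)$. Let $o(Z)$ be the sum of the classes $[B]$ over the strata of the second kind. This sum is unchanged by refinement, so it defines an additive map $o\colon K_0^{\GG_m}(k)\to K_0(k)$.

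Let $\GG_m$ act linearly on $\Aff^N$ with nonzero weights. Decomposing $\Aff^N$ into coordinate tori gives
\begin{equation}\label{eq:o}
o(\Aff^N)=(N)_\LL,\qquad o(\Aff^N\times Z)=\LL^N o(Z)\quad\text{if $Z$ has no fixed points.}
\end{equation}

\subsection{A Quot scheme}
Put $i=\ind\al$, and take $h=i$ in Section~\ref{sec:words}. For $g\mid i$ set
\[y_g=[G_{g,i}(\al)]-[G_{g,i}(\al')].\]

\begin{pro}\label{pro:quot}
Suppose that $y_e=0$ for all divisors $e<g$ of $i$, and that the characteristic is zero or greater than $g$. Then $\LL\,(g^2-1)_\LL\;y_g=0$.
\end{pro}
\begin{proof}
Call a class constructed from $\al$ \emph{invariant} if it is unchanged when $\al$ is replaced by $\al'$. By Theorem~\ref{thm:words}, flag varieties of level less than $g$ have invariant classes.

Write $A_i(\al)\otimes k_s=\End V$. For $d\le g$, let $\Quot_d$ be the twisted form of the scheme of length $d$ quotients of $V^\vee\otimes k_s[t]$. Let $Q_d$ and $H_d$ be the subvarieties of quotients supported at $t=0$ and away from $t=0$, respectively. The group $\GG_m$ acts by scaling $t$.

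The fixed points of $\Quot_d$ correspond to graded submodules. So its fixed components are the flag varieties $\Fl_\lambda$ of subspaces of $V$ of dimensions $\lambda_1\ge\lambda_2\ge\cdots$, where $\lambda$ runs over the partitions of $d$. For $d>0$ they have level less than $g$, except when $d=g$ and $\lambda=(g)$.

We use the Bia\l ynicki-Birula theorem over an arbitrary field \cite{He}: a smooth projective $\GG_m$-variety is the union of the attracting cells of its fixed components, and each cell is locally a vector bundle with nonzero weights. Apply it to the Quot scheme on $\PP^1$. Then $\Quot_d$ is the union of the attracting cells of the $\Fl_\lambda$, and $Q_d$ is the union of their repelling cells. The ranks of the cells do not depend on $\al$. The attracting cell of $\Fl_{(g)}=G_{g,i}(\al)$ is open of rank $g^2$; its fibre records the action of $t$ on a $g$-dimensional quotient of $V^\vee$. The repelling cell thus has rank $0$. By \eqref{eq:o}, the classes
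\begin{equation}\label{eq:inv}
[Q_d]\ \ (d<g),\qquad o(Q_g),\qquad [Q_g]-[G_{g,i}],\qquad o(\Quot_g)-(g^2)_\LL[G_{g,i}]
\end{equation}
are invariant.

Next we decompose quotients according to their support. Splitting off the part at $t=0$ and using \eqref{eq:o} gives
\begin{equation}\label{eq:support}
o(\Quot_g)=o(Q_g)+\sum_{d=1}^{g}[Q_{g-d}]\,o(H_d).
\end{equation}
Let $\nu=(\nu_m)$ satisfy $\sum m\nu_m=d$. Let $C_\nu$ parametrise tuples of pairwise coprime, separable, monic polynomials $f_m$ of degree $\nu_m$, with $f_m(0)\neq0$. Let $W_\nu\to C_\nu$ be the product of the Weil restrictions of the $Q_m$ along the universal \'etale covers $\{f_m=0\}$.

The local coordinate $t/c-1$ at a root $c$ defines a morphism $\bigsqcup_\nu W_\nu\to H_d$. This coordinate is invariant under scaling. So the morphism is equivariant when $\GG_m$ acts on the covers and trivially on the $Q_m$. By our assumption on the characteristic, closed points of $\Aff^1_K$ of degree at most $g$ are separable over any field $K\supseteq k$. Hence the morphism is bijective on field-valued points, and $o(H_d)=\sum_\nu o(W_\nu)$.

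By Lemma~\ref{lem:weil} and \eqref{eq:inv}, the class $o(W_\nu)$ is invariant unless $\nu_g=1$. In that case $W_\nu=\GG_m\times Q_g$, and $o(W_\nu)=[Q_g]$. So \eqref{eq:support} shows that $o(\Quot_g)-[Q_g]$ is invariant. By \eqref{eq:inv}, this means that $((g^2)_\LL-1)\,y_g=0$.
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{thm:flags}
Let $\Fl_{\mathbf d}(A_n(\al))$ have level $g$. Suppose that the characteristic is zero or greater than $g$, or that $\ind\al$ is squarefree. Then
$[\Fl_{\mathbf d}(A_n(\al))]=[\Fl_{\mathbf d}(A_n(\al'))]$.
\end{thm}
\begin{proof}
We use induction on $i=\ind\al$, over all extensions of $k$, and then on $g$. Every flag variety to which we apply the induction has level at most $g$. By Theorem~\ref{thm:words} it suffices to show that $y=y_g$ vanishes. By Theorem~\ref{thm:SB} we may assume $1<g<i$. If the index of $\al$ is less than $i$ at every point of $Z$, then $[Z]y=0$.

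Write $i=i_1i_2$, where $i_2$ is the largest divisor of $i$ prime to $g$. Write $\al=\al_1+\al_2$ with $\ind\al_j=i_j$. Put $Y=G_{g,i}(\al)$ and $Y'=G_{g,i}(\al')$. The class $\al_2$ splits at every point of $Y$ and of $Y'$.

\smallskip
\emph{Case 1: $i_1>g$.} This does not occur if $i$ is squarefree. The variety $Z=G_{g,i_1}(\al_1)$ kills $y$. The product $[Y][Z]$ is the value at $\al$ of the word $(g,i)(g,i_1)$. By induction applied at the points of $Y'$, the product $[Y'][Z]$ is the value of the same word at $\al'$. So \eqref{eq:c2} and Proposition~\ref{pro:quot} give
\[(i_1/g)_{\LL^{g^2}}\;y=0,\qquad \LL\,(g^2-1)_\LL\;y=0.\]
Suppose that $q$ is a common zero of these two polynomials in some field. Then $q\neq0$ and $q^{g^2}=q$, so $(i_1/g)_q=(g^2-1)_q=0$. This is impossible, because every prime dividing $i_1/g$ divides $g$. The two polynomials therefore generate the unit ideal, and $y=0$.

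\smallskip
\emph{Case 2: $i_1=g$.} Then $i_2>1$, and $X_{i_2}(\al_2)$ kills $y$. Hence $(i_2)_\LL\,y=0$.

Put $B=A_g(\al_1)$ and $D=A_i(\al)$. Let $A$ be either $B$ or $D$, and write $m$ for its degree and $\beta$ for its class. Over $k_s$ write $B=\End W$ and $A=\End V$. The space $\PP\Hom(W,V)$ descends to $X_{gm}(\beta-\al_1)$. Let $\Inj(A)$ be its open subset of injective maps. Every nonzero map factors through an injection from a unique quotient of $W$. Solving the resulting recursion gives
\begin{equation}\label{eq:inj}
[\Inj(A)]=\sum_{g=e_0>e_1>\dots>e_s>0}(-1)^s\,[\Fl_{g-e_1,\dots,g-e_s}(B)]\,[X_{e_sm}(\beta-\al_1)].
\end{equation}
The last factor is defined over $k$, since $\ind(\beta-\al_1)$ divides $m$.

By induction and Theorem~\ref{thm:SB}, the right-hand side of \eqref{eq:inj} is unchanged when $\al$ is replaced by $\al'$. Taking the image of a map defines a morphism $\Inj(D)\to Y$. Its fibres are $\Inj(B)$, because $\al=\al_1$ at the points of $Y$. So $[\Inj(D)]=[\Inj(B)][Y]$, and it follows that $[\Inj(B)]\,y=0$.

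The index drops at every point of a nontrivial flag variety of $B$. So the terms of \eqref{eq:inj} with $s>0$ kill $y$. For $A=B$ the remaining term is $[\PP^{g^2-1}]$, whence $(g^2)_\LL\,y=0$. Since $g^2$ and $i_2$ are coprime, $y=0$.
\end{proof}

Applying the theorem at every point of a base gives a statement which has content even over an algebraically closed field.

\begin{cor}
Let $S$ be a variety in characteristic zero. Let $\mathcal A,\mathcal A'$ be Azumaya algebras on $S$ which are Amitsur equivalent at every point. Then their flag bundles of any given type have the same class in $K_0(k)$.\qed
\end{cor}

\subsection{Subrings}
Let $H\subseteq\Br(k)$ be a finite $p$-group. Choose generators $\beta_1,\dots,\beta_s$ successively, taking $\beta_j$ of minimal index among the elements of $H$ outside $pH+\sum_{l<j}\ZZ\beta_l$. These are the minimal bases of Karpenko and Merkurjev \cite{KM} when $pH=0$. Put $Y_H=\prod_jX_{\ind\beta_j}(\beta_j)$.

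\begin{thm}\label{thm:rings}
Let $k$ have characteristic zero.
\begin{enumerate}
\item The classes $[Y_H]$ form a basis of the $\ZZ[\LL]$-algebra generated by the Severi--Brauer varieties of $p$-primary classes.
\item If $\ind\al=p^a$, the classes $[G_{p^j,p^a}(\al)]$ with $0\le j\le a$ form a basis of the $\ZZ[\LL]$-algebra generated by the flag varieties of all generators of $\ZZ\al$.
\end{enumerate}
Both bases remain linearly independent over $\ZZ[\LL]$ in the Grothendieck ring of integral Chow motives.
\end{thm}
\begin{proof}
The classes in (2) span, by Theorems~\ref{thm:words} and~\ref{thm:flags}. For (1), consider a product $\prod_l X_{n_l}(\gamma_l)$, where the $\gamma_l$ generate $H$. A factor whose Brauer class is generated by the others contributes $(n_l)_\LL$. So we may assume that the $\gamma_l$ give a basis of $H/pH$.

Suppose that $\gamma_l=\beta_l$ for $l<j$, and write $\beta_j=\sum c_l\gamma_l$. Some $c_l$ with $l\geq j$ is prime to $p$. For this $l$, minimality gives $\ind\beta_j\mid n_l$. At every point of the product of the other factors we have $\beta_j=c_l\gamma_l$. By Theorem~\ref{thm:SB}, we may replace $X_{n_l}(\gamma_l)$ by $X_{n_l}(\beta_j)$ without changing the class of the product. Repeating this and using \eqref{eq:cells}, we obtain a polynomial multiple of $[Y_H]$.

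For independence, we use the homomorphism from $K_0(k)$ to the Grothendieck ring of Chow motives which sends a smooth projective variety to its motive \cite{Bit}. For a motive $M$ over a field $K\supseteq k$, let $t_K(M)=\sum_j r_jq^j$, where $r_j$ is the rank of the degree pairing
\[\mathrm{CH}_j(M)/p\times\mathrm{CH}^j(M)/p\to\FF_p.\]
This invariant is additive, and multiplying by $\LL$ multiplies it by $q$. It vanishes on a variety all of whose closed points have degree divisible by $p$. It is nonzero on a variety with a $K$-point.

Given a nontrivial relation among the $[Y_H]$, choose $H$ minimal with nonzero coefficient, and put $K=k(Y_H)$. By Amitsur's theorem, the kernel of $\Br(k)\to\Br(K)$ is $H$. So $t_K$ kills every term except that of $H$, a contradiction.

Given a nontrivial relation in (2), choose $j$ maximal with nonzero coefficient. Let $K$ be the function field of $G_{p^j,p^a}(\al)$. Then $\ind\al_K=p^j$ by index reduction \cite{SV}. Again $t_K$ kills exactly the other terms, a contradiction.
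\end{proof}

\end{document}
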